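# The reliability function below the critical rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The reliability function $E(R)$ of a general discrete memoryless channel has been known since 1967 at rate zero and above the critical rate. We determine it on an interval below the critical rate for every channel that has an output reachable from all inputs. For these channels we also prove that the sphere-packing bound is tight only where it meets the random-coding bound. For the pentagon typewriter channel, which has no such output, a separate argument determines $E(R)$ exactly on 82% of the interval between the zero-error capacity and the capacity.

## 1. Background and results

Let $W$ be a channel with finite alphabets $\mathcal X,\mathcal Y$ and positive capacity. Let $P_e(n,M)$ be the least error probability of a code with $M$ words of length $n$, and let
$$E(R)=\limsup_n -\tfrac1n\log P_e(n,\lceil e^{nR}\rceil).$$
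We use nats, except for the pentagon, where we use bits. For an input distribution $P$ put
$$E_{sp}(R,P)=\min_{V:\,I(P,V)\le R}D(V\|W|P),\qquad E_r(R,P)=\min_V\big[D(V\|W|P)+|I(P,V)-R|^+\big].$$
Write $E_{sp}(R)$ and $E_r(R)$ for the maxima over $P$.

### Previous results

Attributions are from memory, as I could not consult the literature.

* Fano, Gallager, and Shannon–Gallager–Berlekamp [1] proved $E_r\le E\le E_{sp}$; see also [2]. The *critical rate* $R_{cr}>0$ is the least rate above which the two bounds coincide. For channels with no zero-error capacity, [1] also determines $E(0^+)$.
* Equality $E=E_r$ on an interval below $R_{cr}$ is known for the binary symmetric channel (Barg–McGregor [3] for a range of crossover probabilities, extended by Burnashev [4]). It is also known for the Gaussian channel (Burnashev; Ben-Haim–Litsyn). These proofs use the special geometry of Hamming space or the sphere. I know of no such result for general channels.
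* The pentagon channel has $W(y|x)=\frac12$ for $y\in\{x,x+1\}\subset\mathbb Z_5$. Its capacity is $C=\log\frac52$, and its zero-error capacity is $C_0=\log\sqrt5$ (Lovász). On $(C_0,C)$, random coding gives $E(R)\ge C-R$. Dalai and Polyanskiy [5] showed that this inequality is strict for $R<1.166$, that $E(R)\le 3.44\,(C-R)$, and that $0.1660\le E(C_0^+)\le0.5528$. Their journal paper [6] improves the upper bound. To my knowledge, $E(R)$ was not known at any rate in $(C_0,C)$.

### New results

Say that $W$ has a *common output* if some symbol $*$ satisfies $W(*|x)>0$ for every $x$. This includes all channels with positive entries, all erasure channels, and every binary-input channel whose two inputs can be confused.

**Theorem 1.** Let $W$ have a common output.

(a) Every $R^*>0$ with $E_r(R^*)=E_{sp}(R^*)$ has a neighbourhood on which $E=E_r$. In particular, there is $\eta>0$ such that
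$$E(R)=E_r(R)\qquad\text{for all }R\ge R_{cr}-\eta .$$

(b) If $R>0$ and $E_r(R)<E_{sp}(R)$, then $E(R)<E_{sp}(R)$.

Some hypothesis is needed, since both statements fail for a noiseless channel.

For the pentagon, let $h$ be the binary entropy and $\kappa=(\sqrt5-1)^{1/2}$. For $\frac12\le\delta<1-\frac1{\sqrt5}$ define
$$\tau(\delta)=\frac{(\kappa\sqrt{1-\delta}-\sqrt\delta)^2}{\sqrt5},\qquad R_{LP}(\delta)=C_0+h(\tau(\delta))+\tau(\delta)\log\kappa^2 .$$
The function $R_{LP}$ decreases from $R_1:=R_{LP}(\frac12)=1.1895\ldots$ to $C_0=1.1609\ldots$

**Theorem 2.** For the pentagon channel,
$$E(R)=\log\tfrac52-R\qquad\text{for }R_1\le R\le C=1.3219\ldots$$
If $R=R_{LP}(\delta)\le R_1$, then
$$C-R\le E(R)\le C-R+1-h(\delta)<C-R+0.0081.$$

With the lower bound of [5], this gives $0.1660\le E(C_0^+)\le0.1691$.

**Idea for Theorem 1.** Degrade the channel output slightly and condition on the result. What remains is a small subcode on a very noisy channel. On that subcode, the Bhattacharyya kernel with its diagonal removed is close to a positive semidefinite kernel, and this forces exactly the random-coding amount of confusion. The conditioning is modelled on the straight-line argument of [1], and the use of positivity on Delsarte's method.

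## 2. Reduction to a fixed composition

In Sections 2–5, $W$ has a common output $*$. Constants $c>0$, which may change from line to line, and constants in $O(\cdot)$ depend **only on $W$**. Terms $o(\cdot)$ refer to $n\to\infty$ with all other parameters fixed, and are uniform over codewords.

Consider codes of lengths $n\to\infty$, possibly along a subsequence, with at least $e^{nR-o(n)}$ words, all of composition $P_n$, where $P_n\to P$. Let $D_{\mathbf x}$ be the disjoint decoding sets and $p_n$ the maximal error probability. Let $E(R,P)$ be the supremum of $\limsup-\frac1n\log p_n$ over such sequences.

Expurgation and passage to the most frequent composition give $E(R)\le\sup_PE(R,P)$. Classically [2],
$$E_r(R,P)\le E(R,P)\le E_{sp}(R,P).$$
Both bounds are at most $\log(1/w)$, where $w=\min_xW(*|x)$. They and their maxima over $P$ are convex in $R$, hence continuous for $R>0$.

We recall the standard tilted channels. For $\rho>0$, the minimum of $D(V\|W|P)+\rho I(P,V)$ is attained by
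$$V_\rho(y|x)=W(y|x)^{\frac1{1+\rho}}q(y)^{\frac\rho{1+\rho}}/\zeta(x).$$
Here $q=PV_\rho$ has the same support as $PW$, and the normalizer satisfies $\zeta(x)\le1$ by Hölder's inequality. Thus
$$q(y)^{\frac1{1+\rho}}=\sum_xP(x)W(y|x)^{\frac1{1+\rho}}/\zeta(x).\tag{1}$$
In particular $q(*)\ge w$ and $V_\rho(*|x)\ge w$.

For $\rho=1$ put
$$r(P)=I(P,V_1),\qquad R_0(P)=D(V_1\|W|P)+r(P)=-2\sum_xP(x)\log\zeta(x).$$
Then $E_r(R,P)=R_0(P)-R$ for $R\le r(P)$, and $E_r(R,P)=E_{sp}(R,P)$ for $R\ge r(P)$. Substitution and data processing give, for $V\ll W$,
$$D(V\|W|P)+I(P,V)-R_0(P)=2D(V\|V_1|P)-D(PV\|q)\ge D(V\|V_1|P).\tag{2}$$

Put $\Delta(R,P)=E_{sp}(R,P)-E_r(R,P)$. We will prove the following uniform statement.

**Theorem 3.** There is $c=c(W)>0$ such that, for all $P$ and all $R>0$:

(a) $E(R,P)=E_r(R,P)$ if $R\ge r(P)-c\,r(P)^{17}$;

(b) $E(R,P)\le E_{sp}(R,P)-cR^2\Delta(R,P)^2$.

**Proof that Theorem 3 implies Theorem 1.** For (b), let $g=E_{sp}(R)-E_r(R)>0$. If $\Delta(R,P)\le g/2$, then $E(R,P)\le E_{sp}(R)-g/2$. Otherwise $E(R,P)\le E_{sp}(R)-cR^2g^2/4$. Take the supremum over $P$.

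If (a) fails, there are $R_m\to R^*$ and $P_m$ with $E(R_m,P_m)>E_r(R_m)$. Theorem 3(a) gives $r(P_m)-R_m\ge cR_m^{17}$, which is bounded away from zero. Theorem 3(b) gives $\Delta(R_m,P_m)\to0$.

Let $V$ attain $E_{sp}(R_m,P_m)$, and let $V_1$ be the tilted channel for $P_m$. By (2), $D(V\|V_1|P_m)\le\Delta(R_m,P_m)\to0$. Pinsker's inequality and uniform continuity of mutual information give
$$r(P_m)-R_m\le I(P_m,V_1)-I(P_m,V)\to0,$$
a contradiction. ∎

## 3. Conditioning on a degraded output

For $0<t\le\frac12$, let $N_t$ be the channel that replaces a symbol by $*$ with probability $t$ and otherwise leaves it unchanged. Given $\mathbf u\in\mathcal Y^n$ and a word $\mathbf x$ with $W^n(\mathbf u|\mathbf x)>0$, define the unnormalized measure
$$\mu^t_{\mathbf x}(\mathbf y)=\frac{W^n(\mathbf y|\mathbf x)\,N_t^n(\mathbf u|\mathbf y)}{W^n(\mathbf u|\mathbf x)}.$$

**Lemma 4.** Take a code sequence as in Section 2 and finitely many values of $t$. Let $V$ satisfy $I(P,V)<R$, with $V(\cdot|x)\ll W(\cdot|x)$ and $V(\cdot|x)\ll PV$ for all $x$. For large $n$ there are a word $\mathbf u$ and a subcode $S$ with $|S|\ge e^{n(R-I(P,V))-o(n)}$ such that every $\mathbf x\in S$ satisfies:

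* $V^n(\mathbf u|\mathbf x)>0$, and $(\mathbf x,\mathbf u)$ has joint type $P\times V+o(1)$;
* for each chosen $t$,
$$\mu^t_{\mathbf x}(D_{\mathbf x}^c)\le p_n\,e^{nD(V\|W|P)+o(n)}.\tag{3}$$

*Proof.* Choose $\mathbf x$ uniformly among the $M$ codewords, and draw $\mathbf u$ from $V^n(\cdot|\mathbf x)$. With probability $1-o(1)$ the joint type is within $n^{-1/3}$ of $P_n\times V$. For such pairs,
$$V^n(\mathbf u|\mathbf x)=W^n(\mathbf u|\mathbf x)e^{nD(V\|W|P)+o(n)}=(PV)^n(\mathbf u)e^{nI(P,V)+o(n)}.$$
Also $\sum_{\mathbf u}W^n(\mathbf u|\mathbf x)\mu^t_{\mathbf x}(D_{\mathbf x}^c)\le p_n$. By Markov's inequality, both listed properties hold with probability at least $\frac12$. If $S_{\mathbf u}$ is the set of codewords having them, then
$$\tfrac12\le M^{-1}e^{nI(P,V)+o(n)}\sum_{\mathbf u}(PV)^n(\mathbf u)\,|S_{\mathbf u}|.$$
So some $S_{\mathbf u}$ is large enough. ∎

Fix $\mathbf u$. Put $J=\{i:u_i=*\}$ and $\lambda=t/(1-t)$. Define $a(x)\in\mathbb R^{\mathcal Y}$ by
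$$a(x)_y=\sqrt{W(y|x)/W(*|x)},$$
so that $a(x)_*=1$. Let $a_{\mathbf x}=(a(x_i))_{i\in J}$. On $(\mathbb R^{\mathcal Y})^J$ use the inner product $\langle f,g\rangle=\frac1n\sum_{i\in J}f_i\cdot g_i$, with norm $\|\cdot\|$. Functions of vectors are taken entrywise.

The measure $\mu^t_{\mathbf x}$ is supported on words that agree with $\mathbf u$ outside $J$. On those words,
$$\mu^t_{\mathbf x}(\mathbf y)=(1-t)^n\prod_{i\in J}\big(1_{y_i=*}+\lambda\, a(x_i)_{y_i}^2\big).\tag{4}$$
Consequently
$$\sum_{\mathbf y}\sqrt{\mu^t_{\mathbf x}\mu^t_{\mathbf x'}}=(1-t)^n\prod_{i\in J}\big(1+\lambda\,a(x_i)\cdot a(x_i')\big)=e^{nt(\langle a_{\mathbf x},a_{\mathbf x'}\rangle-1)+O(nt^2)}.\tag{5}$$

The next lemma is a variant of Berlekamp's zero-rate argument. The symmetrization by Ramsey's theorem follows ideas of Komlós and Blinovsky, as used by Bondaschi and Dalai.

**Lemma 5.** There is $c_*=c_*(W)>0$ with the following property. Let $0<\gamma\le1$ and $t=c_*\gamma$. Suppose $A\subseteq S$, $|A|\to\infty$, and every convex combination of $\{a_{\mathbf x}:\mathbf x\in A\}$ has squared norm at least $1+\gamma$. Then
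$$\max_{\mathbf x\in A}\mu^t_{\mathbf x}(D^c_{\mathbf x})\ge e^{c\gamma^2n-o(n)}.$$

*Proof.* Put $b_{\mathbf x}=a_{\mathbf x}\log a_{\mathbf x}$, with $0\log0=0$. Fix a large integer $j$ and order $A$. Colour each pair $\mathbf x<\mathbf x'$ by the four inner products of $a_{\mathbf x},b_{\mathbf x}$ with $a_{\mathbf x'},b_{\mathbf x'}$, rounded to accuracy $1/j$. For large $n$, Ramsey's theorem gives a monochromatic set of $2j$ words.

Let $a^-,b^-$ be the averages over its first half and $a^+,b^+$ those over its second half. Expanding the squares shows that $\|a^--a^+\|^2$ and $\|b^--b^+\|^2$ are $O(1/j)$. For $\mathbf x$ in the first half, $\mathbf x'$ in the second, and $j$ large, we therefore have
$$\langle a_{\mathbf x},a_{\mathbf x'}\rangle=\|a^-\|^2+O(1/j)\ge1+\tfrac34\gamma,$$
$$\omega:=\langle b_{\mathbf x},a_{\mathbf x'}\rangle-\langle a_{\mathbf x},b_{\mathbf x'}\rangle=\langle b^-,a^+\rangle-\langle a^-,b^+\rangle+O(1/j)\in[-\tfrac\gamma4,\tfrac\gamma4].$$

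Under the probability measure proportional to $\sqrt{\mu^t_{\mathbf x}\mu^t_{\mathbf x'}}$, the variable $\ell=\log(\mu^t_{\mathbf x}/\mu^t_{\mathbf x'})$ is a sum of independent bounded terms. By (4) its mean is $2nt\omega+O(nt^2)$. Since $\min(\mu,\mu')=\sqrt{\mu\mu'}\,e^{-|\ell|/2}$, Jensen's inequality and (5) give
$$\sum_{\mathbf y}\min(\mu^t_{\mathbf x},\mu^t_{\mathbf x'})\ge\exp\big(nt\gamma/2-O(nt^2)-O(\sqrt n)\big).$$
The left side is at most $\mu^t_{\mathbf x}(D^c_{\mathbf x})+\mu^t_{\mathbf x'}(D^c_{\mathbf x'})$. Take $c_*$ small. ∎

## 4. Proof of Theorem 3(b)

We may assume $R<r(P)$, since otherwise $\Delta(R,P)=0$. Let $0<R'<R$. By Lagrange duality, $E_{sp}(R',P)$ is attained by some $V=V_\rho$ with $I(P,V)=R'$. By (2), $\Delta(R',P)>0$. Comparing $V_\rho$ with $V_1$ in the minimization that defines $V_\rho$ gives
$$0<\Delta(R',P)\le(\rho-1)(r(P)-R')\le(\rho-1)\log|\mathcal X|.\tag{6}$$

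Let $(X,Y)\sim P\times V$, $q=PV$ and $\ell(x,y)=\log(V(y|x)/q(y))$. Put $\bar a=\mathbb E[a(X)\mid Y=*]$. When $q(y)>0$, the formula for $V_\rho$ yields
$$\bar a_y=\sqrt{q(y)/q(*)}\;\mathbb E\big[e^{(\rho-1)(\ell(X,y)-\ell(X,*))/2}\,\big|\,Y=y\big].$$
We have $\mathbb E\,\ell(X,Y)=R'$ and $\mathbb E\,\ell(X,*)\le\log\mathbb E\,e^{\ell(X,*)}=0$. Two applications of Jensen's inequality give
$$q(*)\,|\bar a|^2\ge e^{(\rho-1)R'}\ge1+(\rho-1)R'.$$

Put $\gamma=cR'\Delta(R',P)$. By (6), a small $c$ ensures $\gamma\le\min\{1,(\rho-1)R'/2\}$. Apply Lemma 4 with this $V$ and $t=c_*\gamma$.

Then $|S|\to\infty$ and $|J|/n\to q(*)$. For every $\mathbf x\in S$, the average of $a(x_i)$ over $J$ is $\bar a+o(1)$. Hence every convex combination of the $a_{\mathbf x}$ has squared norm at least $q(*)|\bar a|^2-o(1)\ge1+\gamma$. Lemma 5 and (3) give
$$E(R,P)\le E_{sp}(R',P)-c\gamma^2.$$
Let $R'\uparrow R$. ∎

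## 5. Proof of Theorem 3(a)

Write $r=r(P)$, which we may assume positive, and $q=PV_1$. Choose
$$\delta=c_0r^4,\qquad 0<\varepsilon\le\varepsilon_0=c_1\delta^4,\qquad\sigma=\varepsilon\sqrt\delta,$$
where $c_0,c_1$ are sufficiently small in terms of $W$. The constants $c$ and $O(\cdot)$ below do not depend on $c_0,c_1$. Recall that $r\le\log|\mathcal X|$.

Set
$$V(y|x)=(1-\varepsilon)V_1(y|x)+\varepsilon1_{y=*},\qquad R=I(P,V)+\sigma.$$
Convexity of mutual information gives $R\le(1-\varepsilon)r+\sigma\le r-\varepsilon r/2$. Also $R$ is continuous in $\varepsilon$ and tends to $r$ as $\varepsilon\to0$. These rates therefore cover $[r-\varepsilon_0r/2,\,r)$, an interval whose length is a constant times $r^{17}$. It suffices to prove $E(R,P)\le R_0(P)-R$ at each of them.

Let $\Lambda=2D(V\|V_1|P)-D(PV\|q)$. Then $0\le\Lambda=O(\varepsilon)$, and (2) gives
$$D(V\|W|P)-\Lambda-\sigma=R_0(P)-R.$$
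Apply Lemma 4 with two values of $t$: the value $\varepsilon$, and the value used in Step 1, which depends only on $\delta$ and $W$. We get $|S|\ge e^{n\sigma-o(n)}$. By (3), it remains to show that for one of the two values,
$$\max_{\mathbf x\in S}\mu^t_{\mathbf x}(D^c_{\mathbf x})\ge e^{n(\Lambda+\sigma)-o(n)}.\tag{7}$$
Throughout, $n$ is large, so $o(1)$ terms can be absorbed into $O(\varepsilon)$.

### Step 1. Reduction to nearly orthogonal words

Let $z_y=\sqrt{q(y)/q(*)}$. We also write $z$ for the vector $(z)_{i\in J}$, and put $\tilde a_{\mathbf x}=a_{\mathbf x}-z$. By (1) and the joint type of $(\mathbf x,\mathbf u)$, every $\mathbf x\in S$ satisfies
$$\frac1{|J|}\sum_{i\in J}a(x_i)=z+O(\varepsilon),\qquad\|z\|^2=1+O(\varepsilon),\qquad\langle\tilde a_{\mathbf x},z\rangle=O(\varepsilon).\tag{8}$$
Up to $O(\varepsilon)$, the number $\|a_{\mathbf x}\|^2$ equals
$$\sum_xP(x)\frac{V_1(*|x)}{W(*|x)}=\sum_xP(x)\frac{q(*)}{V_1(*|x)\,\zeta(x)^2}\ge e^{R_0(P)}\ge1+r.$$
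Here we used Jensen's inequality and $\sum_xP(x)\log V_1(*|x)\le\log q(*)$. Hence
$$\|\tilde a_{\mathbf x}\|^2\ge r-O(\varepsilon).\tag{9}$$

Join distinct words of $S$ when $|\langle\tilde a_{\mathbf x},\tilde a_{\mathbf x'}\rangle|>\delta$. Suppose some word has at least $2n$ neighbours. Then for $n$ of them the inner product has the same sign. Every convex combination $v$ of their vectors $\tilde a$ has $\|v\|\ge c\delta$, so (8) gives $\|z+v\|^2\ge1+c\delta^2$. Apply Lemma 5 with $\gamma=c\delta^2$ and $t=c_*\gamma$. It proves (7), because $\Lambda+\sigma=O(\varepsilon)\le c\delta^4$.

Otherwise the graph has an independent set of size at least $|S|/(2n)$. After shrinking $S$, we may therefore assume
$$L:=|S|=e^{n\sigma+o(n)},\qquad|\langle\tilde a_{\mathbf x},\tilde a_{\mathbf x'}\rangle|\le\delta\quad(\mathbf x\ne\mathbf x').\tag{10}$$
From now on $t=\varepsilon$, and we drop the superscript on $\mu$.

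### Step 2. Positivity survives removal of the diagonal

Let $\alpha_{\mathbf x}(\mathbf y)=\prod_{i\in J}a(x_i)_{y_i}$. For $0\le s,s'\le3n^{-1/3}$ define
$$G(s,s')=\sum_{\mathbf x\ne\mathbf x'}\sum_{\mathbf y}\sqrt{\mu_{\mathbf x}\mu_{\mathbf x'}}\;\alpha_{\mathbf x}^s\alpha_{\mathbf x'}^{s'},$$
where $\mathbf y$ ranges over the common support. We claim that, uniformly in $s,s'$,
$$G(s,s)\ge L^2e^{n\Lambda-o(n)},\qquad G(s,s')\le2\sqrt{G(s,s)\,G(s',s')}.\tag{11}$$

In $\mathbb R\oplus\mathbb R^{\mathcal Y}$ put
$$\psi_s(x)=\big(1,\sqrt\lambda\,a(x)^{1+s}\big),\qquad \xi=\frac{(1,\sqrt\lambda\,z)}{\sqrt{1+\lambda/q(*)}}.$$
The vector $\xi$ has unit length. Write $\psi_s(x)=(\psi_s(x)\cdot\xi)\,(\xi+v_s(x))$ with $v_s(x)\perp\xi$. Set
$$g_s(\mathbf x)=(1-\varepsilon)^{n/2}\prod_{i\in J}\psi_s(x_i)\cdot\xi,\qquad\beta_i=v_s(x_i)\cdot v_{s'}(x_i').$$
By (4),
$$G(s,s')=\sum_{\mathbf x\ne\mathbf x'}g_s(\mathbf x)\,g_{s'}(\mathbf x')\prod_{i\in J}(1+\beta_i).$$
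Since $a(x)\cdot z=1/V_1(*|x)$, we have
$$g_0(\mathbf x)=\prod_{i=1}^n\frac{V(u_i|x_i)}{V_1(u_i|x_i)}\sqrt{\frac{q(u_i)}{PV(u_i)}},\qquad\text{so}\qquad g_s(\mathbf x)=e^{n\Lambda/2+o(n)}.\tag{12}$$
Expansion in $\lambda=\varepsilon+O(\varepsilon^2)$ gives
$$\beta_i=\varepsilon\,(a(x_i)-z)\cdot(a(x_i')-z)+O(\varepsilon^2).$$

Let $k=\lceil7\delta\varepsilon n\rceil$. Let $T(\mathbf x,\mathbf x')=\sum_{j\le k}e_j(\beta)$, where $e_j$ is the $j$-th elementary symmetric polynomial. We estimate $T$ off and on the diagonal.

If $\mathbf x\neq\mathbf x'$, then (10) gives $|\sum_i\beta_i|\le2\delta\varepsilon n$. For complex $\omega$ with $|\omega|=e$,
$$\Big|\prod_i(1+\omega\beta_i)\Big|\le\exp\Big(\operatorname{Re}\omega\sum_i\beta_i+\frac{e^2}2\sum_i\beta_i^2\Big)\le e^{6\delta\varepsilon n}.$$
Cauchy's estimate gives $|e_j(\beta)|\le e^{6\delta\varepsilon n-j}$. Therefore
$$\Big|T(\mathbf x,\mathbf x')-\prod_i(1+\beta_i)\Big|\le e^{-\delta\varepsilon n}.\tag{13}$$
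On the diagonal, since $\beta_i=O(\varepsilon)$ and $\delta$ is small,
$$|T(\mathbf x,\mathbf x)|\le\delta^{-k}\prod_i(1+\delta|\beta_i|)\le e^{O(n\varepsilon\delta\log(1/\delta))}\le e^{n\sigma/2}.\tag{14}$$

Now define
$$\Phi_s=\sum_{\mathbf x\in S}g_s(\mathbf x)\bigoplus_{A\subseteq J,\ |A|\le k}\ \bigotimes_{i\in A}v_s(x_i),\qquad m_s=\sum_{\mathbf x\in S}g_s(\mathbf x).$$
We use the ordinary Euclidean inner product on these tensors. The component $A=\emptyset$ shows that $|\Phi_s|\ge m_s$. Moreover,
$$\Phi_s\cdot\Phi_{s'}=\sum_{\mathbf x,\mathbf x'}g_s(\mathbf x)\,g_{s'}(\mathbf x')\,T(\mathbf x,\mathbf x').$$
By (12)–(14),
$$|G(s,s')-\Phi_s\cdot\Phi_{s'}|\le m_sm_{s'}\big(e^{-\delta\varepsilon n}+L^{-1}e^{n\sigma/2+o(n)}\big)\le o(1)\,|\Phi_s||\Phi_{s'}|.$$
Together with (12) and Cauchy–Schwarz, this proves (11).

### Step 3. Balancing the two likelihoods

For an asymmetric channel, a Bhattacharyya coefficient can exceed the pairwise error probability exponentially. The second inequality in (11) rules out this loss in the sum.

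Put $\theta=n^{-2/3}$, $m=\lceil n^{1/3}\rceil$ and $F_j=\log G(j\theta,j\theta)$ for $0\le j\le m+1$. On the support of $\mu_{\mathbf x}$ we have $|\log\alpha_{\mathbf x}|=O(n)$. Hence $|F_{j+1}-F_j|=O(n^{1/3})$.

The $m$ second differences of $F$ telescope, so some $1\le j\le m$ satisfies $F_{j+1}+F_{j-1}-2F_j\le O(1)$. With $s=j\theta$, (11) gives
$$G(s+\theta,s-\theta)\le O(1)\,G(s,s).$$

Normalize the summands of $G(s,s)$ to a probability distribution on triples $(\mathbf x,\mathbf x',\mathbf y)$. The last inequality says that $(\alpha_{\mathbf x}/\alpha_{\mathbf x'})^\theta$ has mean $O(1)$. By symmetry, so does its reciprocal. Thus $|\log(\alpha_{\mathbf x}/\alpha_{\mathbf x'})|=O(n^{2/3})$ with probability at least $\frac12$.

We have $\mu_{\mathbf x}/\mu_{\mathbf x'}=(\alpha_{\mathbf x}/\alpha_{\mathbf x'})^2$ and $(\alpha_{\mathbf x}\alpha_{\mathbf x'})^s=e^{o(n)}$. It follows that
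$$\Sigma:=\sum_{\mathbf x\ne\mathbf x'}\sum_{\mathbf y}\min(\mu_{\mathbf x},\mu_{\mathbf x'})\ge e^{-o(n)}G(s,s)\ge L^2e^{n\Lambda-o(n)}.\tag{15}$$

### Step 4. From pairwise errors to decoding errors

Fix $\mathbf x\neq\mathbf x'$ in $S$. Put
$$f=\sqrt{a_{\mathbf x}a_{\mathbf x'}},\qquad d_y=\frac1n\sum_{i\in J}\Big(\sqrt{a(x_i)_y}-\sqrt{a(x'_i)_y}\Big)^2.$$
By (8), $d_y\le2z_y+O(\varepsilon)$. By (9) and (10), $\sum_yd_y\ge c\|a_{\mathbf x}-a_{\mathbf x'}\|^2\ge cr$. Hence
$$\sum_yz_yd_y\ge\tfrac12\sum_yd_y^2-O(\varepsilon)\ge cr^2.$$
So there is $c_2=c_2(W)>0$ with
$$\langle f,z\rangle=\tfrac12\langle a_{\mathbf x}+a_{\mathbf x'},z\rangle-\tfrac12\sum_yz_yd_y\le1-3c_2r^2.$$

Call a third word $\mathbf x''\in S$ *exceptional* for this pair if $\langle f,\tilde a_{\mathbf x''}\rangle>c_2r^2$. Suppose there are $K'\ge1$ exceptional words, and let $v$ be the average of their vectors $\tilde a$. Since $\|f\|=O(1)$, (10) gives
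$$2\delta\le cr^4\le\|v\|^2\le\delta+O(1/K').$$
Thus every pair has at most $K=O(1/\delta)$ exceptional words.

For a nonexceptional $\mathbf x''$, (4) gives
$$\sum_{\mathbf y}\min(\mu_{\mathbf x},\mu_{\mathbf x'},\mu_{\mathbf x''})\le\sum_{\mathbf y}(\mu_{\mathbf x}\mu_{\mathbf x'})^{1/4}\mu_{\mathbf x''}^{1/2}=e^{n\varepsilon(\langle f,a_{\mathbf x''}\rangle-1)+O(n\varepsilon^2)}\le e^{-c_2r^2\varepsilon n}\le e^{-2n\sigma}.$$

For each $\mathbf y$, rank the words of $S$ by decreasing $\mu_{\mathbf x}(\mathbf y)$, and let $\mu_{(2)}(\mathbf y)$ be the second value. A pair inside the top $K+2$ contributes at most $\mu_{(2)}(\mathbf y)$ to $\Sigma$. For any other pair, some nonexceptional third word precedes its lower-ranked member, so the minimum over the pair equals the minimum over that triple. Therefore
$$\Sigma\le(K+2)^2\sum_{\mathbf y}\mu_{(2)}(\mathbf y)+L^3e^{-2n\sigma}.$$
The last term is negligible compared with (15), since $\Lambda\ge0$. At each $\mathbf y$, the decoder fails for at least one of the two highest-ranked words. Hence
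$$\sum_{\mathbf x\in S}\mu_{\mathbf x}(D^c_{\mathbf x})\ge\sum_{\mathbf y}\mu_{(2)}(\mathbf y)\ge L^2e^{n\Lambda-o(n)}.$$
Dividing by $L$ proves (7). This completes the proofs of Theorems 3 and 1. ∎

## 6. The pentagon: proof of Theorem 2

Notation in this section is independent of Sections 2–5.

Take a code with $M$ words. Let $L(\mathbf y)$ be the number of codewords that can produce $\mathbf y$. The optimal average error probability is
$$p=\frac1{M2^n}\sum_{\mathbf y}|L(\mathbf y)-1|^+.$$
So the probability that $L(\mathbf Y)\ge2$, averaged over codewords, is at most $2p$. Keep the better half of the code, and let $M$ and $L$ now refer to it. Then
$$\pi:=\max_{\mathbf x}\Pr[L(\mathbf Y)\ge2\mid\mathbf x]\le4p.$$
We may assume the words are distinct, since otherwise $\pi=1$.

Let $MA_w$ be the number of ordered pairs of codewords whose difference lies in $\{0,\pm1\}^n$ and has $w$ nonzero entries. The union bound is
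$$U=\sum_{w\ge1}A_w2^{-w}=\frac{T}{M2^n},\qquad T:=\sum_{\mathbf y}L(\mathbf y)(L(\mathbf y)-1).$$

### A converse to the union bound

**Lemma 6.** Every code satisfies $\pi\ge\min\{U/n^2,\ 2^{-7n/54-o(n)}\}$.

*Proof.* If outputs with $L\le n$ contribute at least $T/n$ to $T$, then $\sum_{\mathbf y:L\ge2}L\ge T/n^2$, so $\pi\ge U/n^2$. Assume that they contribute less.

Give each compatible pair $(\mathbf x,\mathbf y)$ probability $(L(\mathbf y)-1)/T$. Put $\mathbf Z=\mathbf Y-\mathbf X\in\{0,1\}^n$. Given $\mathbf X$, it takes at most $\pi2^n$ values. Hence
$$-\log\pi\le n-H(\mathbf Z|\mathbf X)\le\sum_i\big(1-H(Z_i|\mathbf X,\mathbf Z_{-i})\big).\tag{16}$$
We show that each summand is at most $\frac7{54}+o(1)$.

Fix $i$ and $\mathbf y_{-i}$. Let $m_j$ count the codewords that are compatible with $\mathbf y_{-i}$ and have $x_i=j$. The list size at $y_i=j$ is $L_j=m_{j-1}+m_j$. Put $N_j=L_j+L_{j+1}$ and $\psi(t)=1-h(\frac{1+t}2)$. This $\mathbf y_{-i}$ contributes
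$$\frac1T\sum_jm_j(N_j-2)\,\psi\Big(\frac{|m_{j+1}-m_{j-1}|}{N_j-2}\Big)$$
to the $i$-th summand, where terms of weight zero are omitted.

Over all $\mathbf y_{-i}$, the terms with $N_j\le n$ contribute at most $1/n$. In the other terms, uniform continuity of $\psi$ lets us replace $N_j-2$ by $N_j$ in an upper bound, at total cost $o(1)$. Those terms occur only when $\max_jL_j>n/2$, and then $\sum_jL_j^2\le(1+o(1))\sum_jL_j(L_j-1)$. It therefore suffices to prove
$$\sum_jm_jN_j\,\psi\Big(\frac{|m_{j+1}-m_{j-1}|}{N_j}\Big)\le\frac7{54}\sum_j(m_j+m_{j+1})^2.\tag{17}$$

We have
$$\psi(t)=\sum_{k\ge1}\frac{t^{2k}}{2k(2k-1)\ln2}.$$
The coefficients sum to $1$ and the first is less than $\frac34$, so $\psi(t)\le(3t^2+t^4)/4$ on $[0,1]$. Also $N\psi(d/N)$ increases in $d$ and decreases in $N$. The $j$-th term on the left of (17) is thus at most
$$\sum_{l=j\pm1}m_j(2m_j+m_l)\,\psi\Big(\frac{m_l}{2m_j+m_l}\Big).$$

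Group these terms by the edges of the pentagon. By homogeneity, take the masses on an edge to be $x$ and $1-x$. Put $t=\frac{1-x}{1+x}$, $t'=\frac x{2-x}$ and $s=t+t'$. Then
$$\tfrac23\le s\le1,\qquad3tt'=1-s,\qquad x(1-x)=\frac{2(1-s)}{2+s}.$$
The edge contributes at most
$$\frac{x(1-x)}4\big(3s+t^3+t'^3\big)=\frac{s(1-s)(2+s+s^2)}{2(2+s)}.$$
On $[\frac23,1)$ the logarithmic derivative of this expression is at most $\frac32-3+1<0$. Its value at $s=\frac23$ is $\frac7{54}$. This proves (17). ∎

### A lower bound on the union bound

The next lemma uses the positive definite functions of [5], the polynomial of McEliece–Rodemich–Rumsey–Welch, and the spectrum method of Kalai–Linial, which is also used in [6].

**Lemma 7.** Let $\frac12\le\delta<1-1/\sqrt5$ and $M=2^{nR+o(n)}$ with $R>R_{LP}(\delta)$. Then
$$U\ge2^{-n(\log5-R-h(\delta))-o(n)}.$$

*Proof.* Define Krawtchouk polynomials by $\sum_jK_j(w)z^j=(1+\kappa^2z)^{n-w}(1-z)^w$. The polynomials $p_j=K_j/\sqrt{K_j(0)}$ are orthonormal for the probability distribution
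$$b(w)=\tbinom nw\kappa^{2w}5^{-n/2}.$$
Products of the $p_j$ have nonnegative expansions in the $p_j$. Indeed, $K_j$ is an elementary symmetric polynomial in variables $\chi\in\{\kappa^2,-1\}$, which satisfy $\chi^2=(\kappa^2-1)\chi+\kappa^2$, and $\kappa>1$.

Put $\varphi=\kappa^2/2$. On $\mathbb Z_5$, the functions $k_0=1_0+\varphi1_{\pm1}$ and $k_1=1_0-\frac121_{\pm1}$ have nonnegative Fourier transforms, and $k_0$ has sum $\sqrt5$. Expanding $(k_0+\kappa^2zk_1)^{\otimes n}$ shows that $\varphi^wK_j(w)$, extended by zero outside $\{0,\pm1\}^n$, is positive definite. Sum over pairs of codewords and keep only the zero frequency for $j=0$. This gives
$$\sum_{w\ge0}A_w\varphi^wf(w)\ge M5^{-n/2}f_0\qquad\text{whenever }f=\sum_jf_jp_j\text{ with all }f_j\ge0.\tag{18}$$

The three-term recurrence is $wp_j=\alpha_jp_j-\beta_jp_{j+1}-\beta_{j-1}p_{j-1}$, where
$$\alpha_j=\frac{\kappa^2(n-j)+j}{\sqrt5},\qquad\beta_j=\frac{\kappa\sqrt{(j+1)(n-j)}}{\sqrt5}.$$
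Let $\tau=\tau(\delta)$ and $k=\lfloor\tau n\rfloor$. Let $d$ be the least eigenvalue of the corresponding tridiagonal matrix on indices $0,\dots,k$. By Perron–Frobenius it has a nonnegative unit eigenvector $v$. A test vector that is constant on the last $\lfloor\sqrt n\rfloor$ indices and zero elsewhere gives
$$d\le n(\kappa\sqrt{1-\tau}-\sqrt\tau)^2/\sqrt5+o(n)=\delta n+o(n).$$

Put $\Gamma=\sum_{j\le k}v_jp_j$ and
$$f=(d+1-w)\Gamma^2=\Gamma^2+\beta_kv_k\,p_{k+1}\Gamma.$$
Then all $f_j\ge0$ and $f_0=1$. Also
$$f(0)\le(n+1)\sum_{j\le k}\tbinom nj\kappa^{2j}=o(M5^{-n/2}),$$
because $R>R_{LP}(\delta)$. Since $f(w)\le0$ for $w\ge d+1$, (18) yields
$$\sum_{1\le w\le d+1}A_w2^{-w}\big(\kappa^w\Gamma(w)\big)^2\ge M5^{-n/2}2^{-o(n)}.\tag{19}$$

It remains to prove
$$\big(\kappa^w\Gamma(w)\big)^2\le5^{n/2}2^{-nh(\delta)+o(n)}\qquad(0\le w\le d+1).\tag{20}$$
For any $w=\delta n+o(n)$, this inequality follows from $b(w)\Gamma(w)^2\le1$. So it suffices to show that $\kappa^w\Gamma(w)$ is positive and nondecreasing for integers $0\le w\le\delta n$.

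Let $s=\kappa^{-1}\sqrt{\delta/(1-\delta)}\in[\kappa^{-1},1)$. The Krawtchouk difference equation is
$$\kappa^2(n-w)K_j(w+1)=\big(\kappa^2(n-w)+w-\sqrt5\,j\big)K_j(w)-wK_j(w-1).$$
The expression $\kappa^2(n-w)(1-s)-w(s^{-1}-1)$ decreases in $w$ and equals $\sqrt5\,\tau n$ at $w=\delta n$. Induction on $w$ therefore gives $K_j(w+1)\ge sK_j(w)>0$ for $j\le k$ and $0\le w\le\delta n$. Since $v\ge0$ and $\kappa s\ge1$, this proves (20). Substituting (20) into (19) proves the lemma. ∎

### Conclusion of the proof

Lemmas 6 and 7 show that, for $R>R_{LP}(\delta)$,
$$E(R)\le\max\{\tfrac7{54},\ C-R+1-h(\delta)\}.\tag{21}$$
Now $C-R_1=0.1323\ldots>\frac7{54}=0.1296\ldots$ For $R=R_{LP}(\delta)\le R_1$, apply (21) with $\delta'\downarrow\delta$. This gives the second assertion of Theorem 2, since $1-h(1-1/\sqrt5)<0.0081$.

Let $R_1<R<C$, and choose $R'$ with $R_1<R'<\min\{R,\,C-\frac7{54}\}$. By (21) with $\delta=\frac12$, we have $E(R')\le C-R'$. Theorem 1 of [1, Part I] gives
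$$P_e(n_1+n_2,M)\ge P_e(n_1,M;\ell)\,P_e(n_2,\ell+1),$$
where $P_e(n_1,M;\ell)$ is the least error probability for decoding into lists of size $\ell$. Counting outputs gives $P_e(n_1,M;\ell)\ge1-\ell\,2^{n_1C}/M$.

Take $M=\lceil2^{nR}\rceil$, $n_2=\big\lceil\frac{n(C-R)+1}{C-R'}\big\rceil$, $n_1=n-n_2$ and $\ell=\lfloor2^{n_2R'}\rfloor$. The first factor is at least $\frac12$. The second is at least $2^{-n(C-R)-o(n)}$. Hence $E(R)\le C-R$, which matches the random-coding bound. The case $R=C$ follows by monotonicity. ∎

## 7. What remains open

Theorem 1 does not determine $E(R)$ at all low rates, and I have not optimized $\eta$. For the pentagon, [5] and Theorem 2 show that the rate above which $E(R)=C-R$ lies between $1.166$ and $1.190$. Its exact value remains open, as does the exact value of $E(C_0^+)$.
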